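\documentclass[a4paper, 11pt]{amsart}
\usepackage{amsmath, amssymb, amsthm, mathrsfs}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{ex}[thm]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\calr}{\mathcal{R}}
\newcommand{\calp}{\mathcal{P}}
\newcommand{\calo}{\mathcal{O}}
\newcommand{\calh}{\mathscr{H}}
\newcommand{\calk}{\mathscr{K}}
\newcommand{\ve}{\varepsilon}
\newcommand{\act}{\curvearrowright}
\newcommand{\sd}{\bigtriangleup}
\newcommand{\Act}{\mathrm{Act}}
\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}
\numberwithin{equation}{section}

\begin{document}

\title[Stable actions and graded representations]{Stable actions of countable groups\\ and graded representations}
\author{Claude}
\date{Autonomous unpublished manuscript}
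\subjclass[2020]{37A20, 22D10, 22D55}
\keywords{Measured equivalence relations, stability, inner amenability, group extensions, relative property (T), the Haagerup property}

\begin{abstract}
A countable group is called stable if the orbit equivalence relation of one of its ergodic, free and probability-measure-preserving actions absorbs the ergodic hyperfinite equivalence relation of type ${\rm II}_1$.
We characterize the stable groups among all countable groups in terms of unitary representations, and show that a generic action of a stable group is stable.
As an application, Kida's criterion for stability of a central extension is extended to every extension whose kernel carries a mean invariant under translation and conjugation.
We also show that a group with the Haagerup property is stable if and only if it is inner amenable.
\end{abstract}

\maketitle

\section{Introduction}

Let $\calr_0$ be the ergodic hyperfinite equivalence relation of type ${\rm II}_1$.
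An ergodic, free and probability-measure-preserving (p.m.p.) action with orbit equivalence relation $\calr$ is \textit{stable} if $\calr\simeq \calr\times\calr_0$, and a countable group is \textit{stable} if it admits such an action.
The problem of determining the stable groups goes back to Jones-Schmidt \cite{js}.
They prove that a stable group $G$ is \textit{inner amenable}, that is, there are probability measures $p_k$ on $G$ such that
\begin{equation}\label{inner}
\lim_{k\to\infty}\sum_{g\in G}|p_k(sgs^{-1})-p_k(g)|=0\quad\text{for every }s\in G,
\end{equation}
and $p_k\to 0$ pointwise.
They ask whether the converse holds (\cite[Proposition 4.1 and Problem 4.2]{js}).
Kida \cite{kida-inn} shows that it does not, using property (T).

Stability has since been characterized in two situations.
The first is that of a group $G$ with a central subgroup $C$.
Kida \cite[Theorem 1.1]{kida-srt} proves that $G$ is stable when the pair $(G,C)$ fails to have property (T), and that stability descends from $G$ to $G/C$ when the pair has property (T).
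In \cite{kida-sce}, he proves that stability lifts from $G/C$ to $G$.
Thus $G$ is stable exactly when $(G,C)$ does not have property (T) or $G/C$ is stable.
The second situation is that of linear groups, or more generally of groups with the minimal condition on centralizers.
Tucker-Drob \cite[Theorem 16]{td} proves that such a group $G$ is stable exactly when $(G,\mathscr{I}(G))$ does not have property (T), where $\mathscr{I}(G)$ is a characteristic subgroup called the inner radical.

This paper gives a criterion valid for every countable group $G$.
A \textit{graded representation} of $G$ is a unitary representation $(\sigma,\calh)$ together with an orthogonal decomposition
\[\calh=\bigoplus_{g\in G}\calh_g\quad\text{such that}\quad \sigma(s)\calh_g=\calh_{sgs^{-1}}\quad\text{for all }s,g\in G.\]
The operator $\sigma(g)$ then preserves $\calh_g$.
The \textit{twist} is the unitary $\theta$ on $\calh$ that agrees with $\sigma(g)$ on $\calh_g$ for each $g\in G$.
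We call the graded representation \textit{fully twisted} if $\theta$ fixes no non-zero vector.

\begin{thm}\label{thm-main}
For a countable group $G$, the following conditions are equivalent:
\begin{enumerate}
\item The group $G$ is stable.
\item Some fully twisted graded representation of $G$ has almost invariant vectors.
\item The ergodic, free and stable actions form a comeager subset of the space of p.m.p.\ actions of $G$ on a non-atomic standard probability space, equipped with the weak topology.
\end{enumerate}
\end{thm}

Condition (ii) can be stated without gradings.
It says that one can choose, for each $g$ in a set of representatives of the conjugacy classes, a (possibly zero) unitary representation $\tau_g$ of the centralizer $C_G(g)$ in which $g$ fixes no non-zero vector, so that $\bigoplus_g\mathrm{Ind}_{C_G(g)}^G\tau_g$ weakly contains the trivial representation.
Non-stability is therefore a form of relative property (T), in which the twist takes the place of a subgroup.

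Our first application concerns extensions.
For a normal subgroup $N$ of $G$, we call a mean on $N$ \textit{$(G\ltimes N)$-invariant} if it is invariant under conjugation by $G$ and under left translation by $N$.
Every central subgroup has such a mean.
Kida \cite[Remark 1.4]{kida-sce} raises the problem of extending his criterion to normal subgroups having such a mean.
The next theorem solves this problem.

\begin{thm}\label{thm-ext}
Let $N$ be a normal subgroup of a countable group $G$, and set $\Gamma=G/N$.
\begin{enumerate}
\item Suppose that $N$ has a $(G\ltimes N)$-invariant mean.
If the pair $(G,N)$ does not have property (T), or if $\Gamma$ is stable, then $G$ is stable.
\item Suppose that the pair $(G,N)$ has property (T).
If $G$ is stable, then so is $\Gamma$.
\end{enumerate}
In particular, when $N$ has a $(G\ltimes N)$-invariant mean, $G$ is stable if and only if $(G,N)$ does not have property (T) or $\Gamma$ is stable.
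\end{thm}

For central $N$, this recovers \cite[Theorem 1.1]{kida-srt} and \cite[Corollary 1.2]{kida-sce}, neither of which is used in the proof.

\begin{ex}
A $(G\ltimes N)$-invariant mean exists in each of the following cases.

(a) The group $G$ is weakly amenable, and $N$ is any amenable normal subgroup.
This is a theorem of Ozawa \cite[Theorem A]{ozawa}.

(b) The group $N$ is the inner radical $\mathscr{I}(G)$ (\cite[Theorem 13 (iii)]{td}).
If $G$ is linear, then $G/\mathscr{I}(G)$ is not inner amenable (\cite[Theorem 13 (xii)]{td}), and we recover Tucker-Drob's criterion.

(c) Every element of $N$ has a finite conjugacy class in $G$.
Indeed, a subgroup of $N$ generated by finitely many of these classes is virtually abelian, and $G$ acts on it through a finite group.
We average an invariant mean over this finite group, and take a weak$^*$ cluster point as the subgroup increases to $N$.
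\end{ex}

\begin{ex}
Both implications in Theorem \ref{thm-ext} (i) fail if $N$ is only assumed to be abelian.
Let $\Gamma$ be the direct product of $\Z$ and the free group of rank two, and set $N=\bigoplus_\Gamma\Z/2\Z$ and $G=N\rtimes\Gamma$.
The group $\Gamma$ is stable.
The pair $(G,N)$ does not have property (T), since $G$ has the Haagerup property (\cite{csv}).
However, the non-amenable group $\Gamma$ acts freely on $G\setminus\Gamma$ by conjugation.
A conjugation-invariant mean on $G$ is thus concentrated on $\Gamma$, and hence on $\Gamma\cap b\Gamma b^{-1}=\{e\}$, where $b$ is any non-trivial element of $N$.
Therefore $G$ is not inner amenable, and is not stable.
\end{ex}

The second application answers the question of Jones-Schmidt affirmatively for groups with the Haagerup property.

\begin{thm}\label{thm-h}
A countable group with the Haagerup property is stable if and only if it is inner amenable.
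\end{thm}

Among these groups, stability was known for those with infinite center (\cite{kida-srt}), and more generally for extensions of amenable groups by asymptotically commutative groups (\cite[Theorem 18 (H5)]{td}).
Schmidt \cite[Problem 4.6]{sch} asks whether every inner amenable group has an ergodic, free and p.m.p.\ action with a non-trivial central sequence in its full group (see \cite{ktd} and \cite{td} for known cases).
Theorem \ref{thm-h} gives a positive answer under the Haagerup property.
We do not settle Schmidt's problem in general.

Finally, we obtain two permanence properties.

\begin{thm}\label{thm-perm}
Let $G$, $G_1$ and $G_2$ be countable groups.
\begin{enumerate}
\item If $G$ acts on a countable set with an invariant mean and every point stabilizer is stable, then $G$ is stable.
In particular, $G$ is stable if it has a stable co-amenable subgroup or is an increasing union of stable subgroups.
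\item The group $G_1\times G_2$ is stable if and only if $G_1$ or $G_2$ is stable.
\end{enumerate}
\end{thm}

Assertion (i) should be compared with \cite[Theorem 17]{td} and \cite[Theorem 4.4]{kerr-td}, where stability of the subgroups has to be witnessed within an action of the whole group.
Assertion (ii) is the counterpart for groups of Marrakchi's theorem on products of equivalence relations (\cite[Theorem B]{mar}).
His theorem covers those actions of $G_1\times G_2$ that are products of actions of the factors.

The main point of Theorem \ref{thm-main} is to pass from a representation to an action, and this is done in two steps.
We first construct an involution in a full group that almost commutes with $G$ and moves an almost invariant set off itself.
Here we combine Gaussian actions, used as in Connes-Weiss \cite{cw} and Kida \cite{kida-srt}, with the Bernoulli shift over the conjugation action, which is used in \cite[Section 9]{kec} to produce central sequences.
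Jones-Schmidt's criterion further requires the involution to be weakly close to the identity, and ours need not be.
The second step removes this requirement.
After taking the product with an arbitrary action, we change coordinates in a way that alters the action of $G$ only slightly and makes the involution trivial on the new factor.
The Baire category theorem then produces stable actions.

\medskip

Section \ref{sec-pre} collects the facts we need on graded representations and Gaussian actions.
Theorem \ref{thm-main} is proved in Section \ref{sec-stab}.
Section \ref{sec-ext} contains the proofs of Theorems \ref{thm-ext} (i) and \ref{thm-h}, Section \ref{sec-quot} that of Theorem \ref{thm-ext} (ii), and Section \ref{sec-perm} that of Theorem \ref{thm-perm}.

\medskip

Throughout, groups are countable and discrete, with neutral element $e$.
Probability spaces are standard, and null sets are ignored.
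Hilbert spaces are separable.
This does not affect condition (ii) of Theorem \ref{thm-main}, because countably many vectors always lie in a separable graded subrepresentation.
We write $\N=\{1,2,\ldots\}$, and use $\sd$ for the symmetric difference.

\section{Preliminaries}\label{sec-pre}

\subsection{Graded representations}

Our reference for unitary representations is \cite{bhv}.
Let $(\sigma,\calh)$ be a unitary representation of $G$.
A sequence $(\eta_n)_n$ in $\calh$ is \textit{asymptotically invariant} if $\Vert\sigma(s)\eta_n-\eta_n\Vert\to 0$ for every $s\in G$.
The representation \textit{has almost invariant vectors} if there is such a sequence of unit vectors.
For a subgroup $N$ of $G$, the pair $(G,N)$ has \textit{property (T)} if every unitary representation of $G$ with almost invariant vectors contains a non-zero $N$-invariant vector.
The group $G$ has the \textit{Haagerup property} if it has a unitary representation with almost invariant vectors whose matrix coefficients all vanish at infinity.

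Graded representations are the unitary version of Yetter-Drinfeld modules over $G$, and the twist is familiar from the theory of the Drinfeld double (see \cite{kassel}).
No result of that theory is needed here.
For a vector $\eta$ of a graded representation, we write $\eta_g$ for its component in $\calh_g$.
The twist $\theta$ commutes with the projection onto each $\calh_g$.
It also commutes with $\sigma(G)$, because for $\xi\in\calh_g$ and $s\in G$,
\[\theta\sigma(s)\xi=\sigma(sgs^{-1})\sigma(s)\xi=\sigma(s)\theta\xi.\]
Since conjugation by $g$ fixes $g$, we moreover have
\begin{equation}\label{component}
(\theta\eta)_g=\sigma(g)\eta_g=(\sigma(g)\eta)_g\quad\text{for all }\eta\in\calh\text{ and }g\in G.
\end{equation}

\begin{lem}\label{lem-twist}
Let $(\sigma,\calh)$ be a graded representation of $G$ with twist $\theta$.
\begin{enumerate}
\item Every $G$-invariant vector is fixed by $\theta$.
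\item Suppose that $\Vert\theta\eta_n-\eta_n\Vert\not\to 0$ for some bounded, asymptotically invariant sequence $(\eta_n)_n$.
Then $G$ has a fully twisted graded representation with almost invariant vectors.
\item Suppose that $(\sigma,\calh)$ is fully twisted, and let $\eta\in\calh$ be a unit vector.
Then the unitary representation $\sigma$ has a grading whose twist $\theta'$ satisfies $\Vert\theta'\eta-\eta\Vert>1$.
\end{enumerate}
\end{lem}

\begin{proof}
Assertion (i) follows from equation (\ref{component}).

For assertion (ii), let $Q$ be the orthogonal projection onto $\ker(\theta-1)^\perp$.
It commutes with $\sigma(G)$ and with the projection onto each $\calh_g$.
Hence $Q\calh=\bigoplus_gQ\calh_g$ is a fully twisted graded representation, and $(Q\eta_n)_n$ is asymptotically invariant.
Since $\Vert\theta\eta_n-\eta_n\Vert\leq 2\Vert Q\eta_n\Vert$, the norms $\Vert Q\eta_n\Vert$ are bounded away from $0$ along a subsequence.
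Normalizing these vectors proves assertion (ii).

In the situation of assertion (iii), the mean ergodic theorem gives $n^{-1}\sum_{k=1}^n\theta^k\eta\to 0$.
There is thus $k\in\N$ with $\mathrm{Re}\,\langle\theta^k\eta,\eta\rangle<1/2$, that is, $\Vert\theta^k\eta-\eta\Vert>1$.
For $h\in G$, let $\calh'_h$ be the direct sum of the spaces $\calh_g$ with $g^k=h$.
This is a grading of $\sigma$, and its twist is $\theta^k$.
\end{proof}

\subsection{Gaussian actions}

The following is a form of the observation of Connes-Weiss \cite{cw} that underlies the construction in \cite{kida-srt}.

\begin{lem}\label{lem-gauss}
Let $(\sigma,\calh)$ be a unitary representation of $G$.
There exist a p.m.p.\ action $G\act(\Omega,\lambda)$ and measurable sets $B(\xi)\subset\Omega$, indexed by the unit vectors $\xi\in\calh$, such that $gB(\xi)=B(\sigma(g)\xi)$ for all $g\in G$, and
\[\frac14\Vert\xi-\xi'\Vert\leq\lambda(B(\xi)\sd B(\xi'))\leq\frac12\Vert\xi-\xi'\Vert\]
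for all unit vectors $\xi$ and $\xi'$.
\end{lem}

\begin{proof}
View $\calh$ as a real Hilbert space with inner product $\mathrm{Re}\,\langle\cdot,\cdot\rangle$, and take the associated Gaussian action $G\act(\Omega,\lambda)$ (\cite[Appendix A.7]{bhv}).
It comes with a real-linear isometry $\xi\mapsto W_\xi$ from $\calh$ into $L^2(\Omega,\lambda,\R)$ such that every $W_\xi$ is a centered Gaussian variable and $W_{\sigma(g)\xi}(\omega)=W_\xi(g^{-1}\omega)$.
The sets $B(\xi)=\{W_\xi\geq 0\}$ satisfy $gB(\xi)=B(\sigma(g)\xi)$.

Let $\phi\in[0,\pi]$ be the angle between $\xi$ and $\xi'$.
Rotation invariance of the standard Gaussian measure on $\R^2$ gives $\lambda(B(\xi)\sd B(\xi'))=\phi/\pi$.
The inequalities follow because $\Vert\xi-\xi'\Vert=2\sin(\phi/2)$ lies between $2\phi/\pi$ and $\phi$.
\end{proof}

\section{Stable actions}\label{sec-stab}

\subsection{Notation and terminology}

Let $G\act(X,\mu)$ be a p.m.p.\ action.
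Following \cite{kida-srt}, we write $U^0x=U(x)x$ for a measurable map $U\colon X\to G$.
The \textit{full group} $[G\ltimes X]$ consists of those $U$ for which $U^0$ is bijective.
For such $U$, the map $U^0$ preserves $\mu$.
We use Jones-Schmidt's criterion in the following form (\cite[Remark 3.3 and Theorem 3.4]{js}; see also \cite[Section 3]{kida-srt}).

\begin{thm}\label{thm-js}
An ergodic, free and p.m.p.\ action $G\act(X,\mu)$ is stable if and only if there exist $U_n\in[G\ltimes X]$ and measurable sets $A_n\subset X$ such that, as $n\to\infty$,
\begin{enumerate}
\item[(a)] $\mu(U_n^0B\sd B)\to 0$ for every measurable $B\subset X$;
\item[(b)] $\mu(\{\,x\mid U_n(sx)\neq sU_n(x)s^{-1}\,\})\to 0$ for every $s\in G$;
\item[(c)] $\mu(sA_n\sd A_n)\to 0$ for every $s\in G$; and
\item[(d)] $\mu(U_n^0A_n\sd A_n)\not\to 0$.
\end{enumerate}
\end{thm}

For a non-atomic probability space $(X,\mu)$, let $\Act(G,X)$ be the set of p.m.p.\ actions of $G$ on it.
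We write $g^a$ for the transformation by which $g$ acts under $a\in\Act(G,X)$.
In the \textit{weak topology}, a neighborhood basis at $a$ is given by the sets
\begin{equation}\label{nbhd}
\{\,b\in\Act(G,X)\mid\mu(s^bB\sd s^aB)<\delta\ \text{for all }s\in F'\text{ and }B\in\mathcal{B}\,\},
\end{equation}
where $F'\subset G$ is finite, $\mathcal{B}$ is a finite family of measurable sets, and $\delta>0$.
This topology is Polish (\cite[Section 10]{kec}).
We need two known facts about it.
The first is due to Glasner-King \cite{gk}, and the second to Glasner-Weiss \cite{gw} and Kerr-Pichot \cite{kp}.
Proofs of both are given in \cite[Sections 10 and 12]{kec}.

\begin{thm}\label{thm-generic}
The free actions are comeager in $\Act(G,X)$.
If $G$ does not have property (T), then the ergodic actions are also comeager in $\Act(G,X)$.
\end{thm}

\subsection{Switches}

Let $G\act(Y,\nu)$ be a p.m.p.\ action.
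A \textit{switch} for this action is a family $D=(D_g)_{g\in G}$ of measurable subsets of $Y$, all but finitely many of them empty, such that
\[D_g\cap D_h=gD_g\cap hD_h=\emptyset\quad\text{if }g\neq h,\qquad D_g\cap hD_h=\emptyset\quad\text{for all }g,h\in G.\]
In particular, $D_e=\emptyset$.
Switches correspond to partial isometries of square zero, which are also the basic objects in Marrakchi's local criterion for stability of an equivalence relation (\cite[Theorem A]{mar}).
We define the \textit{size} of $D$ and its \textit{defect} at $s\in G$ by
\[|D|=\sum_{g\in G}\nu(D_g)\quad\text{and}\quad\partial_sD=\sum_{g\in G}\nu(sD_g\sd D_{sgs^{-1}}).\]

\begin{lem}\label{lem-switch}
Suppose that $G$ has a fully twisted graded representation with almost invariant vectors.
For every finite $F\subset G$ and every $\ve>0$, there exist a p.m.p.\ action $G\act(Y,\nu)$ and a switch $D$ for it such that $|D|>1/128$ and $\partial_sD<\ve$ for all $s\in F$.
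\end{lem}

\begin{proof}
By Lemma \ref{lem-twist} (iii), there are a graded representation $(\sigma,\calh)$ with twist $\theta$ and a unit vector $\eta\in\calh$ such that
\[\Vert\theta\eta-\eta\Vert>1\quad\text{and}\quad\Vert\sigma(s)\eta-\eta\Vert<\ve/3\quad\text{for all }s\in F.\]
Set $p(g)=\Vert\eta_g\Vert^2$, so that $p$ is a probability measure on $G$.
Choose unit vectors $\xi_g\in\calh$ with $\eta_g=\sqrt{p(g)}\,\xi_g$, the choice being arbitrary when $p(g)=0$.
We proceed in three steps.

\medskip

\noindent\textbf{Step 1.} We define the action and the sets $D_g$.

Let $Z=[0,1]^G$, with the product $m$ of the Lebesgue measures, and let $G$ act on it by $(sz)(g)=z(s^{-1}gs)$.
For $z\in Z$ and $s,g\in G$, we set
\[E_s(z)=\{\,h\in G\mid z(h)<p(shs^{-1})/4\,\}\quad\text{and}\quad Z_g=\{\,z\in Z\mid E_e(z)=\{g\}\,\}.\]
The sets $Z_g$ are mutually disjoint, and $m(Z_g)\leq p(g)/4$.
Since $E_e(sz)=sE_s(z)s^{-1}$, we have
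\begin{equation}\label{zg}
s^{-1}Z_{sgs^{-1}}=\{\,z\in Z\mid E_s(z)=\{g\}\,\}.
\end{equation}

Apply Lemma \ref{lem-gauss} to $\sigma$, and put $B_g=B(\xi_g)$.
Let $G$ act diagonally on $(Y,\nu)=(Z\times\Omega,m\times\lambda)$, and set
\[P_g=Z_g\times B_g,\quad Q_g=Z_g\times(\Omega\setminus B_g)\quad\text{and}\quad D_g=P_g\cap g^{-1}Q_g.\]
The sets $P_g$ and $Q_g$, with $g$ running through $G$, are all mutually disjoint, and we have $D_g\subset P_g$ and $gD_g\subset Q_g$.
The family $D=(D_g)_g$ therefore satisfies the disjointness conditions for a switch.
It will be made finite at the end of the proof.

\medskip

\noindent\textbf{Step 2.} We show that $|D|>1/128$.

By equation (\ref{zg}) with $s=g$, a point $z$ belongs to $Z_g\cap g^{-1}Z_g$ if and only if
\[z(g)<p(g)/4\quad\text{and}\quad z(h)\geq\max\{p(h),p(ghg^{-1})\}/4\quad\text{for all }h\neq g.\]
These two conditions are independent, and the second fails with probability at most $\sum_h(p(h)+p(ghg^{-1}))/4=1/2$.
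Hence $m(Z_g\cap g^{-1}Z_g)\geq p(g)/8$.
By Lemma \ref{lem-gauss} and the bound $\Vert\sigma(g)\xi_g-\xi_g\Vert\leq 2$,
\[\lambda(B_g\setminus g^{-1}B_g)=\frac12\lambda(gB_g\sd B_g)\geq\frac18\Vert\sigma(g)\xi_g-\xi_g\Vert\geq\frac1{16}\Vert\sigma(g)\xi_g-\xi_g\Vert^2.\]
Since $D_g=(Z_g\cap g^{-1}Z_g)\times(B_g\setminus g^{-1}B_g)$, we obtain
\[|D|\geq\frac1{128}\sum_{g\in G}\Vert\sigma(g)\eta_g-\eta_g\Vert^2=\frac1{128}\Vert\theta\eta-\eta\Vert^2>\frac1{128}.\]

\medskip

\noindent\textbf{Step 3.} We show that $\partial_sD<\ve$ for $s\in F$.

Fix $s\in F$.
We write $g'=sgs^{-1}$, $d_g=\Vert\sigma(s)\eta_g-\eta_{g'}\Vert$ and $d=\Vert\sigma(s)\eta-\eta\Vert$.
Then $\sum_gd_g^2=d^2$ and $|\sqrt{p(g)}-\sqrt{p(g')}|\leq d_g$.
By equation (\ref{zg}), a point $z$ belongs to $Z_g\sd s^{-1}Z_{g'}$ for at most two $g$, and for no $g$ if $E_e(z)=E_s(z)$.
Using the Cauchy-Schwarz inequality, we get
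\begin{align}\label{est-z}
\sum_gm(sZ_g\sd Z_{g'})&\leq 2m(\{\,z\mid E_e(z)\neq E_s(z)\,\})\leq\frac12\sum_g|p(g)-p(g')|\\
&\leq\frac12\sum_gd_g\bigl(\sqrt{p(g)}+\sqrt{p(g')}\bigr)\leq d.\nonumber
\end{align}
We also have
\[\sqrt{p(g)}\,\Vert\sigma(s)\xi_g-\xi_{g'}\Vert\leq d_g+\bigl|\sqrt{p(g')}-\sqrt{p(g)}\bigr|\leq 2d_g,\]
so Lemma \ref{lem-gauss} implies
\begin{equation}\label{est-b}
\sum_gm(Z_g)\lambda(sB_g\sd B_{g'})\leq\sum_g\frac{p(g)}8\Vert\sigma(s)\xi_g-\xi_{g'}\Vert\leq\frac14\sum_g\sqrt{p(g)}\,d_g\leq\frac d4.
\end{equation}
By inequalities (\ref{est-z}) and (\ref{est-b}), each of the sums $\sum_g\nu(sP_g\sd P_{g'})$ and $\sum_g\nu(sQ_g\sd Q_{g'})$ is at most $5d/4$.
Comparing
\[sD_g=sP_g\cap(g')^{-1}sQ_g\quad\text{with}\quad D_{g'}=P_{g'}\cap(g')^{-1}Q_{g'},\]
we conclude that $\partial_sD\leq 5d/2<\ve$.

\medskip

Finally, replace $D_g$ by $\emptyset$ for all $g$ outside a finite set $K\subset G$.
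This changes the size by $r=\sum_{g\notin K}\nu(D_g)$, and each defect by at most $2r$.
For large $K$, the strict inequalities of Steps 2 and 3 remain valid.
\end{proof}

To a switch $D$ for $G\act(Y,\nu)$, we associate the set $A_D=\bigcup_gD_g$ and the maps $t,U_D\colon Y\to G$ given by
\[t(y)=\begin{cases}g&\text{if }y\in D_g\\ e&\text{if }y\notin A_D,\end{cases}\qquad
U_D(y)=\begin{cases}g&\text{if }y\in D_g\\ g^{-1}&\text{if }y\in gD_g\\ e&\text{otherwise}.\end{cases}\]
The map $U_D^0$ exchanges $D_g$ and $gD_g$.
We define a cocycle $\alpha\colon G\times Y\to G$ by
\[\alpha(g,y)=t(gy)\,g\,t(y)^{-1}.\]
The next lemma says that $\alpha$ is trivial on $U_D$, although it nearly leaves unchanged each element of $G$ at which the defect is small.

\begin{lem}\label{lem-cocycle}
Let $D$ be a switch, with $A_D$, $U_D$ and $\alpha$ as above.
\begin{enumerate}
\item The set $U_D^0A_D$ is disjoint from $A_D$.
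For all $y\in Y$, we have $U_D(U_D^0y)=U_D(y)^{-1}$ and $\alpha(U_D(y),y)=e$.
\item Let $s\in G$.
For all $y$ outside a set of measure at most $2\partial_sD$, we have
\[\alpha(s,y)=s,\qquad U_D(sy)=sU_D(y)s^{-1},\qquad y\in A_D\iff sy\in A_D.\]
\end{enumerate}
\end{lem}

\begin{proof}
In assertion (i), only the last equation needs proof.
If $y\in D_g$, then $t(y)=g$ and $t(gy)=e$, so $\alpha(g,y)=e$.
If $y\in gD_g$, then $t(y)=e$ and $t(g^{-1}y)=g$, so $\alpha(g^{-1},y)=e$.
For the remaining $y$, we have $U_D(y)=e$ and $\alpha(e,y)=e$.

For assertion (ii), write $g'=sgs^{-1}$ and $L_g=D_g\sd s^{-1}D_{g'}$.
The set $\bigcup_g(L_g\cup gL_g)$ has measure at most $2\partial_sD$.
If $y$ is outside this set, then for every $g\in G$,
\[y\in D_g\iff sy\in D_{g'}\quad\text{and}\quad y\in gD_g\iff sy\in g'D_{g'}.\]
This gives the statements on $U_D$ and $A_D$.
It also gives $t(sy)=st(y)s^{-1}$, that is, $\alpha(s,y)=s$.
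\end{proof}

\subsection{Characterization}

We begin with the necessity of condition (ii) in Theorem \ref{thm-main}.
The representation below is the $L^2$-version of the one used in \cite[Section 5]{kida-srt}.

\begin{lem}\label{lem-nec}
If $G$ is stable, then there exist a graded representation of $G$ with twist $\theta$ and a bounded, asymptotically invariant sequence $(\eta_n)_n$ in it such that $\Vert\theta\eta_n-\eta_n\Vert\not\to 0$.
\end{lem}

\begin{proof}
Take a stable action $G\act(X,\mu)$, and $U_n$ and $A_n$ as in Theorem \ref{thm-js}.
Let $G$ act on $G\times X$ by $s(g,x)=(sgs^{-1},sx)$.
This action preserves the product of the counting measure and $\mu$, and so defines a unitary representation $\sigma$ on $\calh=L^2(G\times X)$.
It is graded by $\calh_g=L^2(\{g\}\times X)$, and the twist is induced by the transformation $\Theta(g,x)=(g,gx)$.

Let $\eta_n$ be the characteristic function of $S_n=\{\,(U_n(x),x)\mid x\in A_n\,\}$.
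Then $\Vert\eta_n\Vert\leq 1$.
For $x\in A_n$, the point $s(U_n(x),x)$ lies in $S_n$ as soon as $sx\in A_n$ and $U_n(sx)=sU_n(x)s^{-1}$.
By conditions (b) and (c),
\[\Vert\sigma(s)\eta_n-\eta_n\Vert^2\leq 2\mu(sA_n\setminus A_n)+2\mu(\{\,x\mid U_n(sx)\neq sU_n(x)s^{-1}\,\})\to 0.\]
The sets $\Theta(S_n)$ and $S_n$ project onto $U_n^0A_n$ and $A_n$, respectively.
Hence $\Vert\theta\eta_n-\eta_n\Vert^2\geq\mu(U_n^0A_n\sd A_n)$, and condition (d) finishes the proof.
\end{proof}

We turn to the construction of stable actions.
Fix a non-atomic probability space $(X,\mu)$.
For $a\in\Act(G,X)$ and a measurable map $u\colon X\to G$, we write $u^ax=u(x)^ax$.
Given a finite set $F\subset G$, a finite measurable partition $\calp$ of $X$ and $\ve>0$, let $\calo(F,\calp,\ve)$ be the set of all $a\in\Act(G,X)$ for which there exist a measurable map $u\colon X\to G$ with finite range and a measurable set $A\subset X$ satisfying the following conditions:
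\begin{enumerate}
\item[(1)] $\mu(\{\,x\mid u(u^ax)=u(x)^{-1}\,\})>1-\ve$.
\item[(2)] $\mu(\{\,x\mid x\text{ and }u^ax\text{ lie in the same member of }\calp\,\})>1-\ve$.
\item[(3)] $\mu(\{\,x\mid u(s^ax)=su(x)s^{-1}\,\})>1-\ve$ for all $s\in F$.
\item[(4)] $\mu(s^aA\sd A)<\ve$ for all $s\in F$.
\item[(5)] $\mu(\{\,x\in A\mid u^ax\notin A\,\})>1/128$.
\end{enumerate}

\begin{lem}\label{lem-dense}
The set $\calo(F,\calp,\ve)$ is open in $\Act(G,X)$.
If $G$ has a fully twisted graded representation with almost invariant vectors, then it is dense.
\end{lem}

\begin{proof}
Fix $u$ and $A$, and put $X_g=u^{-1}(g)$.
The left hand sides of conditions (1)--(5) are, in this order,
\begin{gather*}
\sum_g\mu(g^aX_g\cap X_{g^{-1}}),\qquad\sum_g\sum_{P\in\calp}\mu(g^a(X_g\cap P)\cap P),\qquad\sum_g\mu(s^aX_g\cap X_{sgs^{-1}}),\\
\mu(s^aA\sd A),\qquad\sum_g\mu(g^a(X_g\cap A)\setminus A).
\end{gather*}
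Only finitely many $X_g$ are non-empty, so these are continuous functions of $a$.
Thus $\calo(F,\calp,\ve)$ is a union of open sets.

To prove density, pick $a\in\Act(G,X)$ and a neighborhood of $a$ of the form (\ref{nbhd}).
By Lemma \ref{lem-switch}, there are a p.m.p.\ action $G\act(Y,\nu)$ and a switch $D$ for it such that
\[|D|>1/128\quad\text{and}\quad 2\partial_sD<\min\{\ve,\delta\}\quad\text{for all }s\in F\cup F'.\]
Let $A_D$, $t$, $U_D$ and $\alpha$ be associated with $D$.
Conjugating the diagonal action on $(X\times Y,\mu\times\nu)$ by the measure-preserving bijection $(x,y)\mapsto(t(y)^ax,y)$, we obtain the p.m.p.\ action $c$ given by
\[g^c(x,y)=(\alpha(g,y)^ax,\,gy).\]
By Lemma \ref{lem-cocycle} (ii), for $s\in F'$ and $B\in\mathcal{B}$,
\begin{equation}\label{close}
(\mu\times\nu)\bigl(s^c(B\times Y)\sd(s^aB\times Y)\bigr)\leq\nu(\{\,y\mid\alpha(s,y)\neq s\,\})<\delta.
\end{equation}

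Set $u(x,y)=U_D(y)$ and $A=X\times A_D$.
By Lemma \ref{lem-cocycle} (i),
\[u^c(x,y)=(\alpha(U_D(y),y)^ax,\,U_D^0y)=(x,U_D^0y).\]
We check conditions (1)--(5) for the action $c$ and the partition $\{\,P\times Y\mid P\in\calp\,\}$.
The last equation and Lemma \ref{lem-cocycle} (i) show that the sets in conditions (1) and (2) are conull, and that the set in condition (5) has measure $\nu(A_D)=|D|$.
Conditions (3) and (4) follow from Lemma \ref{lem-cocycle} (ii).

Let $\mathcal{Q}$ be the finite partition of $X$ generated by $\calp$, $\mathcal{B}$ and the sets $s^aB$ with $s\in F'$ and $B\in\mathcal{B}$.
For $Q\in\mathcal{Q}$, the spaces $Q\times Y$ and $Q$ are non-atomic and have the same measure.
There is therefore an isomorphism $\Phi\colon(X\times Y,\mu\times\nu)\to(X,\mu)$ with $\Phi(Q\times Y)=Q$ for all $Q\in\mathcal{Q}$.
Define $b\in\Act(G,X)$ by $g^b=\Phi\circ g^c\circ\Phi^{-1}$.
By inequality (\ref{close}), $b$ lies in the given neighborhood of $a$.
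The map $u\circ\Phi^{-1}$ and the set $\Phi(A)$ show that $b\in\calo(F,\calp,\ve)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
Condition (iii) implies condition (i) by the Baire category theorem.
Condition (i) implies condition (ii) by Lemmas \ref{lem-nec} and \ref{lem-twist} (ii).

Assume condition (ii).
By Lemma \ref{lem-twist} (i), a fully twisted graded representation has no non-zero invariant vector.
Hence $G$ does not have property (T).
Choose finite sets $F_1\subset F_2\subset\cdots$ with union $G$, and a refining sequence $(\calp_n)_n$ of finite partitions generating the $\sigma$-algebra of $X$.
By Theorem \ref{thm-generic} and Lemma \ref{lem-dense}, the ergodic and free actions belonging to $\bigcap_n\calo(F_n,\calp_n,1/n)$ form a comeager set.
We show that every such action $a$ is stable.

For each $n$, choose $u_n$ and $A_n$ satisfying conditions (1)--(5) for $F_n$, $\calp_n$ and $1/n$.
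Set
\[I_n=\{\,x\in X\mid u_n(u_n^ax)=u_n(x)^{-1}\,\},\]
so that $\mu(I_n)>1-1/n$.
If $x\in I_n$ and $x'=u_n^ax$, then $u_n^ax'=x$, and hence $u_n(u_n^ax')=u_n(x)=u_n(x')^{-1}$.
Thus $u_n^a$ restricts to an involution of $I_n$.
The map $U_n$ equal to $u_n$ on $I_n$ and to $e$ elsewhere therefore belongs to the full group.

We verify conditions (a)--(d) of Theorem \ref{thm-js}.
If $B$ is a union of members of $\calp_k$, then condition (2) gives $\mu(U_n^0B\sd B)<1/n$ for all $n\geq k$.
Such sets $B$ are dense in the measure algebra, and each $U_n^0$ preserves $\mu$.
Condition (a) follows.
For $s\in F_n$, condition (3) gives
\[\mu(\{\,x\mid U_n(s^ax)\neq sU_n(x)s^{-1}\,\})<1/n+2\mu(X\setminus I_n)<3/n,\]
which proves condition (b).
Condition (c) follows from condition (4).
Finally, condition (5) gives $\mu(U_n^0A_n\setminus A_n)>1/128-1/n$, which proves condition (d).
\end{proof}

Theorem \ref{thm-main}, Lemma \ref{lem-twist} (ii) and Lemma \ref{lem-nec} together yield the following variant.

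\begin{cor}\label{cor-seq}
A countable group is stable if and only if it has a graded representation, with twist $\theta$, containing a bounded, asymptotically invariant sequence $(\eta_n)_n$ with $\Vert\theta\eta_n-\eta_n\Vert\not\to 0$.
\end{cor}

The proof of Lemma \ref{lem-nec} uses neither condition (a), nor ergodicity, nor freeness.
Hence $G$ is stable as soon as some p.m.p.\ action of $G$ admits $U_n$ and $A_n$ satisfying conditions (b)--(d).
This strengthens \cite[Theorem 1.4]{kida-srt}, where condition (a) is assumed as well.

\section{Stable actions of extensions}\label{sec-ext}

Theorem \ref{thm-h} and the first half of Theorem \ref{thm-ext} (i) are both instances of the following lemma.

\begin{lem}\label{lem-indep}
Let $(p_k)_k$ be a sequence of probability measures on $G$ satisfying condition \textup{(\ref{inner})}.
Let $(\tau,\calk)$ be a unitary representation of $G$ with almost invariant vectors such that
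\begin{equation}\label{weak}
\lim_{k\to\infty}\sum_{g\in G}p_k(g)\langle\tau(g)\xi,\xi\rangle=0\quad\text{for every }\xi\in\calk.
\end{equation}
Then $G$ is stable.
\end{lem}

\begin{proof}
Define a graded representation on $\calh=\ell^2(G)\otimes\calk$ by
\[\calh_g=\delta_g\otimes\calk\quad\text{and}\quad\sigma(s)(\delta_g\otimes\xi)=\delta_{sgs^{-1}}\otimes\tau(s)\xi.\]
Let $(\xi_n)_n$ be an asymptotically invariant sequence of unit vectors in $\calk$.
For each $n$, choose $k_n\geq n$ with $|\sum_gp_{k_n}(g)\langle\tau(g)\xi_n,\xi_n\rangle|\leq 1/2$, and set $\eta_n=\sqrt{p_{k_n}}\otimes\xi_n$.
These unit vectors are asymptotically invariant, by condition (\ref{inner}) and the inequality $|\sqrt r-\sqrt{r'}|^2\leq|r-r'|$ for $r,r'\geq 0$.
Since
\[\langle\theta\eta_n,\eta_n\rangle=\sum_{g\in G}p_{k_n}(g)\langle\tau(g)\xi_n,\xi_n\rangle,\]
we have $\Vert\theta\eta_n-\eta_n\Vert\geq 1$.
Corollary \ref{cor-seq} applies.
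\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-h}]
The ``only if'' part is \cite[Proposition 4.1]{js}.
Let $G$ be inner amenable and have the Haagerup property.
Take probability measures $p_k$ satisfying condition (\ref{inner}) and tending to $0$ pointwise, and a representation $\tau$ with almost invariant vectors whose matrix coefficients vanish at infinity.
Then condition (\ref{weak}) holds, and $G$ is stable by Lemma \ref{lem-indep}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-ext} (i)]
The permutations $x\mapsto bsxs^{-1}$ of $N$, with $b\in N$ and $s\in G$, preserve a mean.
By Day's convexity argument, there are probability measures $q_k$ on $N$ such that
\begin{equation}\label{day}
\lim_{k\to\infty}\sum_{x\in N}|q_k(bsxs^{-1})-q_k(x)|=0\quad\text{for all }b\in N\text{ and }s\in G.
\end{equation}

Suppose first that $(G,N)$ does not have property (T).
Let $(\tau,\calk)$ be a unitary representation of $G$ with almost invariant vectors and with no non-zero $N$-invariant vector.
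For $\xi\in\calk$, condition (\ref{day}) with $s=e$ shows that every weak cluster point of the bounded sequence $\sum_xq_k(x)\tau(x)\xi$ is $N$-invariant, and hence is zero.
Thus the $q_k$, viewed as measures on $G$, satisfy condition (\ref{weak}).
They satisfy condition (\ref{inner}) by condition (\ref{day}) with $b=e$.
By Lemma \ref{lem-indep}, $G$ is stable.

Suppose next that $\Gamma$ is stable.
The argument is parallel to the lifting of conjugation-invariant means in \cite[Theorem 13 (viii)]{td}.
Let $\rho\colon G\to\Gamma$ be the quotient map.
By Theorem \ref{thm-main}, $\Gamma$ has a fully twisted graded representation $(\tau,\calk)$ with almost invariant vectors.
Inside $\ell^2(G)\otimes\calk$, we set
\[\calh_g=\delta_g\otimes\calk_{\rho(g)},\quad\calh=\bigoplus_{g\in G}\calh_g\quad\text{and}\quad\sigma(s)(\delta_g\otimes\xi)=\delta_{sgs^{-1}}\otimes\tau(\rho(s))\xi.\]
This is a graded representation of $G$.
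It is fully twisted because $\sigma(g)$ acts on $\calh_g$ as $\tau(\rho(g))$ acts on $\calk_{\rho(g)}$.
It remains to find almost invariant vectors.

Choose a section $\ell\colon\Gamma\to G$ of $\rho$, and define isometries $J_k\colon\calk\to\calh$ by
\[J_k\xi=\sum_{x\in N}\sqrt{q_k(x)}\,\delta_{\ell(\gamma)x}\otimes\xi\quad\text{for }\gamma\in\Gamma\text{ and }\xi\in\calk_\gamma.\]
Fix $s\in G$ and $\gamma\in\Gamma$, and put $\gamma'=\rho(s)\gamma\rho(s)^{-1}$.
There is $b\in N$ with $s\ell(\gamma)s^{-1}=\ell(\gamma')b$, and then $s\ell(\gamma)xs^{-1}=\ell(\gamma')\,bsxs^{-1}$ for all $x\in N$.
For $\xi\in\calk_\gamma$, it follows that
\[\Vert\sigma(s)J_k\xi-J_k\tau(\rho(s))\xi\Vert^2=\Vert\xi\Vert^2\sum_{x\in N}\Bigl|\sqrt{q_k(x)}-\sqrt{q_k(bsxs^{-1})}\Bigr|^2,\]
which tends to $0$ by condition (\ref{day}).
By linearity and density, $\sigma(s)J_k\xi-J_k\tau(\rho(s))\xi\to 0$ for every $\xi\in\calk$ and $s\in G$.
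If $(\xi_n)_n$ is an asymptotically invariant sequence of unit vectors for $\tau$ and $k_n$ grows fast enough, then $(J_{k_n}\xi_n)_n$ is such a sequence for $\sigma$.
By Theorem \ref{thm-main}, $G$ is stable.
\end{proof}

\section{Stable actions of quotients}\label{sec-quot}

As in \cite[Section 5]{kida-srt}, we use relative property (T) to replace almost invariant vectors by $N$-invariant ones.
Thanks to Theorem \ref{thm-main}, these vectors need not be converted back into elements of a full group.

\begin{proof}[Proof of Theorem \ref{thm-ext} (ii)]
Let $\rho\colon G\to\Gamma$ be the quotient map.
By Theorem \ref{thm-main}, there is a fully twisted graded representation $(\sigma,\calh)$ of $G$ with an asymptotically invariant sequence $(\eta_n)_n$ of unit vectors.
Let $\calk$ be the space of $N$-invariant vectors.
Since $N$ is normal, $\calk$ and $\calk^\perp$ are $G$-invariant, and $\sigma$ induces a representation $\tau$ of $\Gamma$ on $\calk$.
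By property (T) of the pair $(G,N)$, the representation on $\calk^\perp$ does not have almost invariant vectors.
The components of the $\eta_n$ in $\calk^\perp$ thus tend to $0$, and $\tau$ has almost invariant vectors.

For $\gamma\in\Gamma$, set $\calh^\gamma=\bigoplus_{g\in\rho^{-1}(\gamma)}\calh_g$ and $\calk_\gamma=\calk\cap\calh^\gamma$.
For $s\in G$, the operator $\sigma(s)$ maps $\calh^\gamma$ onto $\calh^{\rho(s)\gamma\rho(s)^{-1}}$.
In particular, each $\calh^\gamma$ is $N$-invariant, so the projection onto it preserves $\calk$.
Hence $\calk=\bigoplus_\gamma\calk_\gamma$, and this is a grading of $\tau$.

Suppose that $\xi\in\calk_\gamma$ is fixed by $\tau(\gamma)$.
For every $g\in\rho^{-1}(\gamma)$, we have $\sigma(g)\xi=\xi$, and hence $(\theta\xi)_g=\xi_g$ by equation (\ref{component}), where $\theta$ is the twist of $\sigma$.
The other components of $\xi$ are zero.
Thus $\theta\xi=\xi$, and $\xi=0$.
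The graded representation $\tau$ is therefore fully twisted, and $\Gamma$ is stable by Theorem \ref{thm-main}.
\end{proof}

\section{Stable actions of overgroups and products}\label{sec-perm}

\begin{proof}[Proof of Theorem \ref{thm-perm} (i)]
We first note that gradings can be induced.
Let $L$ be a subgroup of $G$ and $(\tau,\calk)$ a fully twisted graded representation of $L$.
Write the space of $\sigma=\mathrm{Ind}_L^G\tau$ as $\calh=\bigoplus_{rL\in G/L}\sigma(r)\calk$, and set
\[\calh_g=\bigoplus_{rL\in G/L,\ r^{-1}gr\in L}\sigma(r)\calk_{r^{-1}gr}\quad\text{for }g\in G.\]
Each summand depends only on the coset $rL$, and the spaces $\calh_g$ form a grading of $\sigma$.
For $\xi\in\calk_{r^{-1}gr}$, we have $\sigma(g)\sigma(r)\xi=\sigma(r)\tau(r^{-1}gr)\xi$.
Hence $\sigma$ is fully twisted.

Now let $G$ act on a countable set $S$ with an invariant mean and with stable stabilizers.
Write $S=\bigsqcup_iG/L_i$.
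By Theorem \ref{thm-main}, each $L_i$ has a fully twisted graded representation $\tau_i$ weakly containing the trivial representation.
By continuity of induction (\cite[Theorem F.3.5]{bhv}), the fully twisted graded representation $\bigoplus_i\mathrm{Ind}_{L_i}^G\tau_i$ weakly contains $\bigoplus_i\ell^2(G/L_i)=\ell^2(S)$.
The latter has almost invariant vectors because $S$ has an invariant mean.
By Theorem \ref{thm-main}, $G$ is stable.

For a co-amenable subgroup $L$, we take $S=G/L$.
For an increasing union $G=\bigcup_nL_n$, we take $S=\bigsqcup_nG/L_n$.
Any weak$^*$ cluster point of the Dirac masses at the cosets $eL_n$ is then an invariant mean.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-perm} (ii)]
The product of a stable action of one factor with an ergodic, free and p.m.p.\ action of the other is a stable action of $G_1\times G_2$.

Conversely, suppose that neither factor is stable.
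Let $(\sigma,\calh)$ be a graded representation of $G_1\times G_2$ with twist $\theta$, and let $(\eta_n)_n$ be a bounded, asymptotically invariant sequence in $\calh$.
The spaces $\bigoplus_{h\in G_2}\calh_{(g,h)}$ with $g\in G_1$ form a grading of the restriction of $\sigma$ to $G_1$.
Its twist $\theta_1$ acts on $\calh_{(g,h)}$ as $\sigma(g,e)$, and preserves this subspace.
In the same way, the restriction to $G_2$ has a grading whose twist $\theta_2$ acts on $\calh_{(g,h)}$ as $\sigma(e,h)$.
Thus $\theta=\theta_1\theta_2$.
Applying Corollary \ref{cor-seq} to $G_1$ and $G_2$, we obtain
\[\Vert\theta\eta_n-\eta_n\Vert\leq\Vert\theta_1\eta_n-\eta_n\Vert+\Vert\theta_2\eta_n-\eta_n\Vert\to 0.\]
By the same corollary, $G_1\times G_2$ is not stable.
\end{proof}

\begin{thebibliography}{99}

\bibitem{bhv} B. Bekka, P. de la Harpe and A. Valette, \textit{Kazhdan's property (T)}, New Math. Monogr. 11, Cambridge Univ. Press, 2008.

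\bibitem{cw} A. Connes and B. Weiss, Property T and asymptotically invariant sequences, Israel J. Math. \textbf{37} (1980), 209--210.

\bibitem{csv} Y. Cornulier, Y. Stalder and A. Valette, Proper actions of wreath products and generalizations, Trans. Amer. Math. Soc. \textbf{364} (2012), 3159--3184.

\bibitem{gk} E. Glasner and J. L. King, A zero-one law for dynamical properties, in \textit{Topological dynamics and applications}, Contemp. Math. 215, Amer. Math. Soc., 1998, 231--242.

\bibitem{gw} E. Glasner and B. Weiss, Kazhdan's property T and the geometry of the collection of invariant measures, Geom. Funct. Anal. \textbf{7} (1997), 917--935.

\bibitem{js} V. F. R. Jones and K. Schmidt, Asymptotically invariant sequences and approximate finiteness, Amer. J. Math. \textbf{109} (1987), 91--114.

\bibitem{kassel} C. Kassel, \textit{Quantum groups}, Grad. Texts in Math. 155, Springer, 1995.

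\bibitem{kec} A. S. Kechris, \textit{Global aspects of ergodic group actions}, Math. Surveys Monogr. 160, Amer. Math. Soc., 2010.

\bibitem{kp} D. Kerr and M. Pichot, Asymptotic Abelianness, weak mixing, and property T, J. Reine Angew. Math. \textbf{623} (2008), 213--235.

\bibitem{kerr-td} D. Kerr and R. Tucker-Drob, Dynamical alternating groups, stability, property Gamma, and inner amenability, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{56} (2023), 59--90; arXiv:1902.04131.

\bibitem{kida-inn} Y. Kida, Inner amenable groups having no stable action, Geom. Dedicata \textbf{173} (2014), 185--192.

\bibitem{kida-srt} Y. Kida, Stable actions of central extensions and relative property (T), Israel J. Math. \textbf{207} (2015), 925--959; arXiv:1309.3739.

\bibitem{kida-sce} Y. Kida, Stable actions and central extensions, Math. Ann. \textbf{369} (2017), 705--722; arXiv:1604.04756.

\bibitem{ktd} Y. Kida and R. Tucker-Drob, Groups with infinite FC-center have the Schmidt property, Ergodic Theory Dynam. Systems \textbf{42} (2022), 1662--1707; arXiv:1901.08735.

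\bibitem{mar} A. Marrakchi, Stability of products of equivalence relations, Compos. Math. \textbf{154} (2018), 2005--2019; arXiv:1709.00357.

\bibitem{ozawa} N. Ozawa, Examples of groups which are not weakly amenable, Kyoto J. Math. \textbf{52} (2012), 333--344.

\bibitem{sch} K. Schmidt, Some solved and unsolved problems concerning orbit equivalence of countable group actions, in \textit{Proceedings of the conference on ergodic theory and related topics, II (Georgenthal, 1986)}, Teubner, 1987, 171--184.

\bibitem{td} R. D. Tucker-Drob, Invariant means and the structure of inner amenable groups, Duke Math. J. \textbf{169} (2020), 2571--2628. Theorem numbers refer to arXiv:1407.7474.

\end{thebibliography}

\end{document}
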